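\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\cd{{\rm cd}_{\Q}}
\def\girth{{\rm girth}}
\def\st{{\rm st}}
\def\proof{\smallskip\noindent{\bf Proof:} }

\title{On top-degree cycles and coarse embeddings\\ of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\noindent{\bf AMS Subject Classification:} 20F65, 20F36, 20J05

\noindent{\bf Keywords:} coarse embeddings, regular maps, $\ell^2$-Betti
numbers, right-angled Artin groups

\noindent{\bf Abstract.} We show that the vanishing of the top-degree
$\ell^2$-Betti number passes from the target to the source of a coarse
embedding, and even of a regular map. A weighted form of this result implies
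that if one right-angled Artin group coarsely embeds in another, then the girth
of the second defining graph is at most the girth of the first.

\section{Introduction}

All groups below are finitely generated and carry a left-invariant word metric.
The word length of $g$ is written $|g|$. A map $f:G\to H$ is {\it regular}
\cite{bst} if there are numbers $L,M\ge1$ such that $f$ is $L$-Lipschitz and
every fiber of $f$ has at most $M$ elements. A Lipschitz map is a {\it coarse
embedding} if $d(f(x),f(y))$ tends to infinity uniformly as $d(x,y)$ does.
Inclusions of subgroups and quasi-isometric embeddings are coarse embeddings,
and coarse embeddings are regular.

A group $G$ acts on the functions $v:G\to\R$ by $(gv)(x)=v(g^{-1}x)$. For
$1\le p<\infty$ and $\delta\ge0$ we consider the submodule
$$\ell^p_\delta(G)=\Big\{v:G\to\R\ \Big|\
\sum_{x\in G}|v(x)|^pe^{\delta|x|}<\infty\Big\}$$
and the ordinary (unreduced) group homology $H_n(G;\ell^p_\delta(G))$. We write
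$\cd G$ for the rational cohomological dimension of $G$ and $b_n^{(2)}(G)$ for
its $n$th $\ell^2$-Betti number.

Graphs are finite and simple, and $|\Gamma|$ is the number of vertices of
$\Gamma$. Adjacency is written $a\sim b$. The {\it star} $\st(a)$ consists of
$a$ and its neighbors. The {\it girth} of a graph is the length of its shortest
cycle, and is infinite for a forest. We write $C_m$ for the cycle of length $m$.
The {\it right-angled Artin group} $A(\Gamma)$ is generated by the vertices of
$\Gamma$, subject to the relations $ab=ba$ for $a\sim b$. We always measure word
length in these generators. For instance, $A(C_3)=\Z^3$ and
$A(C_4)=F_2\times F_2$.

Whether $b_n^{(2)}(G)$ vanishes depends only on the quasi-isometry class of $G$.
This is due to Pansu for groups of type $F_\infty$, and to Mimura, Ozawa, Sako
and Suzuki in general; see \cite{ss} for the history. Vanishing does not pass to
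subgroups in an arbitrary degree, but it does in the top degree, a fact
exploited by Gaboriau and No\^us \cite{gn}. Shalom \cite{sh}, Sauer \cite{sa}
and Li \cite{li} showed how to induce coefficient modules along coarse
embeddings, using the topological couplings of Gromov \cite{gro}.

For right-angled Artin groups, Kim and Koberda \cite{kk} proved that if
$m,n\ge4$, then $A(C_m)$ is isomorphic to a subgroup of $A(C_n)$ exactly when
$m=n+k(n-4)$ for some integer $k\ge0$. Much less is known about coarse
embeddings. Hagen and Sisto \cite{hs} obstruct coarse embeddings of products of
trees, and they raise the general problem of finding obstructions for
right-angled Artin groups. Bensaid, Genevois and Tessera \cite{bgt} proved that
if $A(\Gamma)$ coarsely embeds in $A(\Lambda)$ and $\Gamma$ has an induced cycle
of length at least four, then so does $\Lambda$. They note that their result
detects only the existence of such a cycle. (Both papers also discuss earlier
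work on quasi-isometric embeddings.) These results leave undecided whether
$A(C_m)$ can coarsely embed in $A(C_n)$ when $5\le m<n$.

We show that it cannot. By Theorem \ref{girth}, a regular map
$A(\Gamma)\to A(\Lambda)$ can exist only if
$\girth(\Lambda)\le\girth(\Gamma)$. The proof rests on Theorem \ref{top}, which
transfers top-degree cycles along a regular map between arbitrary groups and
keeps track of their rate of decay. Its unweighted case extends the fact about
subgroups mentioned above to all regular maps (Corollary \ref{betti}). We do not
classify the coarse embeddings between right-angled Artin groups. In particular,
the girth inequality says nothing when $\Lambda$ contains a triangle.

\section{The results}

Fix a regular map $f:G\to H$ with constants $L$ and $M$. Let $\Omega$ be the set
of all $L$-Lipschitz maps $G\to H$ whose fibers have at most $M$ elements, with
the topology of pointwise convergence. Spaces of regular maps were used as
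couplings between amenable groups in \cite{dklt}. The groups $G$ and $H$ have
commuting actions on $\Omega$, given by
$$(g\omega)(x)=\omega(g^{-1}x),\qquad (h\omega)(x)=h\,\omega(x).$$
The set $X=\{\omega\mid\omega(1)=1\}$ is compact, open and metrizable, and
$\Omega$ is the disjoint union of the sets $hX$, $h\in H$.

Let $V$ be an $\R G$-module, and let $\F$ be the space of locally constant,
compactly supported functions $F:\Omega\to V$. Each such function takes finitely
many values. We make $\F$ a $(G\times H)$-module by
$$(gF)(\omega)=g\cdot F(g^{-1}\omega),\qquad (hF)(\omega)=F(h^{-1}\omega).$$
The coinvariants of the two actions are denoted by $\F_G$ and $\F_H$.

For $F\in\F$ there is a finite set $E\subseteq H$ such that $F(\omega)=0$ unless
$\omega(1)\in E$. Since $(g^{-1}\omega)(1)=\omega(g)$, the sum
$$(SF)(\omega)=\sum_{g\in G}g\cdot F(g^{-1}\omega)$$
has at most $M|E|$ non-zero terms. The functions $SF:\Omega\to V$ satisfy
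\begin{equation}\label{S}
S(gF)=SF,\quad (SF)(g\omega)=g\cdot(SF)(\omega),\quad
S(hF)(\omega)=(SF)(h^{-1}\omega).
\end{equation}
The next lemma is standard for proper actions. Our action of $G$ need not be
proper, and $SF$ need not be locally constant.

\begin{lemma}\label{acyclic}
We have $H_q(G;\F)=0$ for $q>0$. If $F\in\F$ and $SF=0$, then $F$ represents
zero in $\F_G$.
\end{lemma}

\proof We use the homogeneous complex $(\R[G^{q+1}]\otimes\F)_G$. To
$\sigma\otimes F$ we associate the map
$\omega\mapsto\sum_g g\sigma\otimes g\cdot F(g^{-1}\omega)$. This identifies the
$q$-chains with the maps $c:\Omega\to\R[G^{q+1}]\otimes V$ that have the
following properties.
\begin{itemize}
\item[(i)] $c(g\omega)=g\cdot c(\omega)$ for all $g$ and $\omega$.
\item[(ii)] The coefficient of each tuple in $c(\omega)$ is a locally constant
function of $\omega$.
\item[(iii)] For some $r$, independent of $\omega$, every tuple occurring in
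$c(\omega)$ has diameter at most $r$ and lies in the set
$D_\omega=\{x\in G\mid |\omega(x)|\le r\}$.
\end{itemize}
Indeed, such a map is determined by the coefficients of the tuples that start
with $1$. These coefficients belong to $\F$, and all but finitely many are zero.
The boundary operator becomes the usual boundary of tuples, applied to each
$c(\omega)$. For the $0$-chain $c$ corresponding to $F$, the sum of the
coefficients of $c(\omega)$ is $(SF)(\omega)$.

Call an element of $\R[G^{q+1}]\otimes V$ {\it closed} if its boundary is zero
or, when $q=0$, if its coefficients add up to zero. Both assertions of the lemma
follow once we show that $c$ is a boundary whenever every $c(\omega)$ is closed.

Fix such a $c$, and take $r$ as in (iii). The sets $D_\omega$ have at most $s$
elements, where $s$ does not depend on $\omega$. For $\rho\ge r$ join two points
of $D_\omega$ if their distance is at most $\rho$, and call the resulting
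components {\it $\rho$-components}. They have diameter at most $s\rho$. We have
$c(\omega)=\sum_Tc_T(\omega)$, where $T$ runs over the $\rho$-components and
$c_T(\omega)$ is the part of $c(\omega)$ made of tuples in $T$.

We claim that for some $\rho$ all the $c_T(\omega)$ are closed. If $q>0$, this
holds for $\rho=r$, because the boundaries of the $c_T(\omega)$ have disjoint
supports. Let $q=0$ and suppose the claim is false. Then for each integer
$k\ge r$ there are $\omega_k$ and a $k$-component $T_k$ of $D_{\omega_k}$ on
which the coefficients of $c(\omega_k)$ have non-zero sum. After passing to a
subsequence we may write $D_{\omega_k}=\{x_1^k,\dots,x_j^k\}$ with $j$ fixed, in
such a way that each sequence $(x_a^k)^{-1}x_b^k$ is either constant or tends to
infinity. This divides the points into clusters of fixed shape whose mutual
distances tend to infinity. For large $k$ the set $T_k$ is a union of clusters.
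So, along a further subsequence, one fixed cluster has non-zero sum for all $k$.

By (i) we may translate each $\omega_k$ so that this cluster is a fixed set $T$
containing $1$. Then $|\omega_k(1)|\le r$, so a subsequence of the $\omega_k$
converges to some $\omega\in\Omega$. The other clusters escape to infinity, and
therefore $D_\omega=T$. By (ii), $c(\omega_k)$ and $c(\omega)$ have the same
coefficients on $T$ for large $k$ in this subsequence. These add up to zero,
since $c(\omega)$ is closed. This contradiction establishes the claim.

With $\rho$ as in the claim, put
$$b(\omega)=\sum_T\frac1{|T|}\sum_{x\in T}x*c_T(\omega),$$
where $x*$ inserts $x$ at the beginning of each tuple. As each $c_T(\omega)$ is
closed, $\partial b=c$. The map $b$ satisfies (i) because
$D_{g\omega}=gD_\omega$, and it satisfies (iii) because the components have
bounded diameter. The component containing a given point $x$ is determined by
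the restriction of $\omega$ to the ball of radius $(s+1)\rho$ about $x$. Hence
$b$ satisfies (ii) as well.
\qed

\medskip
Call a $G$-module $V$ of functions on $G$ {\it solid} if $v\in V$ and
$|u|\le|v|$ imply $u\in V$. The modules $\ell^p_\delta(G)$ are solid. The next
lemma follows the induction arguments of \cite{sa,li}.

\begin{lemma}\label{induce}
If $V$ is solid, then $H_n(G;V)$ is isomorphic to a subspace of $H_n(H;\F_G)$
for every $n$.
\end{lemma}

\proof The decomposition of $\Omega$ into the sets $hX$ shows that $\F$ is a
free $\R H$-module, so $H_q(H;\F)=0$ for $q>0$. By this and Lemma \ref{acyclic},
both Lyndon--Hochschild--Serre spectral sequences of $G\times H$ collapse. They
give
$$H_n(H;\F_G)\cong H_n(G\times H;\F)\cong H_n(G;\F_H).$$
It remains to show that $V$ is a direct summand of the $G$-module $\F_H$.

The map $F\mapsto\sum_hhF$ identifies $\F_H$ with the module of locally
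constant, $H$-invariant functions $\Phi:\Omega\to V$. The constant functions
form a copy of $V$. For $x\in G$ put $(R\Phi)(x)=\Phi(xf)(x)$, where $xf$ is the
translate of $f\in\Omega$. Since $X$ is compact, $\Phi$ takes finitely many
values. Since $V$ is solid, it follows that $R\Phi\in V$. Moreover,
$$R(g\Phi)(x)=\Phi(g^{-1}xf)(g^{-1}x)=(R\Phi)(g^{-1}x).$$
Thus $R$ is an equivariant retraction onto $V$.
\qed

\begin{lemma}\label{separate}
Let $V=\ell^p_\delta(G)$. For each non-zero element of $\F_G$ there is a
homomorphism of $H$-modules $\F_G\to\ell^p_{\delta/L}(H)$ that does not vanish
on it.
\end{lemma}

\proof For $\omega\in\Omega$ and $F\in\F$ define a function on $H$ by
$$(T_\omega F)(h)=(SF)(h\omega)(1)=\sum_{g\in G}F(g^{-1}h\omega)(g^{-1}).$$
By (\ref{S}), the map $T_\omega$ factors through $\F_G$ and is $H$-equivariant.

Let $E$ be the finite set associated with $F$ above. Let $u\in V$ be the
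pointwise maximum of $|v|$ over the finitely many values $v$ of $F$. Then
$$|(T_\omega F)(h)|\le\sum_{g:\ h\,\omega(g)\in E}u(g^{-1}).$$
The condition $h\,\omega(g)\in E$ holds for at most $M|E|$ elements $g$ when $h$
is fixed, and for $|E|$ elements $h$ when $g$ is fixed. It implies
$|h|\le L|g|+C$, where $C$ depends only on $E$ and $\omega(1)$. Hence
$$\sum_h|(T_\omega F)(h)|^pe^{\delta|h|/L}\le
(M|E|)^{p-1}|E|\,e^{\delta C/L}\sum_gu(g^{-1})^pe^{\delta|g|}<\infty .$$
So $T_\omega$ takes its values in $\ell^p_{\delta/L}(H)$.

If $F$ is non-zero in $\F_G$, then Lemma \ref{acyclic} gives $\omega$ and $x$
with $(SF)(\omega)(x)\ne0$. By (\ref{S}) this number equals
$(T_{x^{-1}\omega}F)(1)$.
\qed

\begin{theorem}\label{top}
Let $f:G\to H$ be a regular map with Lipschitz constant $L$, and let
$\cd H\le n$. Let $1\le p<\infty$ and $\delta\ge0$. If
$H_n(G;\ell^p_\delta(G))\ne0$, then $H_n(H;\ell^p_{\delta/L}(H))\ne0$.
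\end{theorem}

\proof Take a resolution $0\to P_n\to\dots\to P_0\to\R\to0$ by projective right
$\R H$-modules. For every $H$-module $N$, the group $H_n(H;N)$ is the space of
cycles in $P_n\otimes_HN$. Let $V=\ell^p_\delta(G)$. By Lemma \ref{induce} there
is a non-zero cycle $z\in P_n\otimes_H\F_G$.

Write $P_n$ as a direct summand of a free module. This embeds $P_n\otimes_HN$ in
a direct sum of copies of $N$, naturally in $N$. Some coordinate of $z$ is
non-zero, and Lemma \ref{separate} provides a homomorphism
$T:\F_G\to\ell^p_{\delta/L}(H)$ that does not vanish on this coordinate. Then
$(1\otimes T)z$ is a non-zero cycle in $P_n\otimes_H\ell^p_{\delta/L}(H)$.
\qed

\begin{corollary}\label{betti}
Suppose that $\cd H\le n$ and $b_n^{(2)}(H)=0$. If there is a regular map
$G\to H$, then $b_k^{(2)}(G)=0$ for all $k\ge n$.
\end{corollary}

\proof We use two standard facts, valid for any group $K$ after
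complexification. First, $b_k^{(2)}(K)$ is the dimension of $H_k(K;\ell^2(K))$
over the group von Neumann algebra $\mathcal N(K)$. Second, a non-zero
$\mathcal N(K)$-submodule of a direct sum of copies of $\ell^2(K)$ has positive
dimension. Both hold because $\ell^2(K)$ lies between $\mathcal N(K)$ and its
algebra of affiliated operators; see \cite{lu}, Chapters 6 and 8.

As in the last proof, $H_n(H;\ell^2(H))$ is a submodule of such a direct sum. It
has dimension zero, so it vanishes. For $k>n$ the group $H_k(H;\ell^2(H))$
vanishes because $\cd H\le n$. Now apply Theorem \ref{top} in each degree
$k\ge n$, with $p=2$ and $\delta=0$.
\qed

\medskip
The inclusion of $F_2^{n-1}$ in $F_2^{n-1}\times\Z$ shows that the range
$k\ge n$ cannot be enlarged. One-relator groups and the groups $F_r\rtimes\Z$
satisfy the hypothesis with $n=2$, see \cite{dil} and \cite{lu}. Since
$b_2^{(2)}(F_2\times F_2)=1$, there is no regular map from $F_2\times F_2$ to
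any of them.

Corollary \ref{betti} does not distinguish the groups $A(C_m)$, $m\ge4$, as they
all have the same $\ell^2$-Betti numbers \cite{dl}. What distinguishes them is
the fastest possible decay of an $\ell^p$ cycle when $p$ is close to $1$. The
next two lemmas bound this decay from both sides.

We need two facts about right-angled Artin groups. The first is the normal form
theorem \cite{gre}. Call a product of syllables $a_1^{e_1}\cdots a_k^{e_k}$,
with all $e_i\ne0$, {\it reduced} if between any two syllables with the same
generator $a$ there is one whose generator lies outside $\st(a)$. A reduced
product has word length $\sum|e_i|$. Two reduced products represent the same
element if and only if they differ by interchanges of neighboring commuting
syllables.

The second fact is that the Salvetti complex is aspherical \cite{ch}. If
$\Lambda$ has no triangle, this complex has dimension at most two. So
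$\cd A(\Lambda)\le2$, and $H_2(A(\Lambda);V)$ is the space of families
$z_{ab}\in V$, indexed by the ordered pairs $a\sim b$, such that
\begin{equation}\label{cycle}
z_{ab}=-z_{ba},\qquad \sum_{b\sim a}(b-1)z_{ab}=0\quad\mbox{for every vertex }a.
\end{equation}

\begin{lemma}\label{lower}
Let $m\ge4$, and let $\Lambda$ be a graph with $\girth(\Lambda)>m$. Let $p>1$
and $\delta>0$. If $H_2(A(\Lambda);\ell^p_\delta(A(\Lambda)))\ne0$, then
$$(m-2)^p\le\left(\frac{2|\Lambda|(p-1)}{\delta}\right)^{p-1}.$$
\end{lemma}

\proof Put $V=\ell^p_\delta(A(\Lambda))$ and take a non-zero solution $z$ of
(\ref{cycle}). Define $y_{ab}=(a-1)(b-1)z_{ab}\in V$. The functions in $V$ decay
exponentially. Hence $a-1$ is injective on $V$ for every generator $a$, and so
$y\ne0$. For the same reason the series $\sum_{e\in\Z}y_{ab}(a^ex)$ converges
absolutely, and it telescopes to zero. Therefore the numbers
$$t(a,x)=\sum_{b\sim a}|y_{ab}(x)|\qquad(x\in A(\Lambda))$$
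satisfy
\begin{equation}\label{line}
t(a,x)\le\sum_{e\ne0}t(a,a^ex).
\end{equation}
We claim that they also satisfy
\begin{equation}\label{link}
(m-2)\,t(a,x)\le\sum_{c\notin\st(a)}t(c,x).
\end{equation}

By (\ref{cycle}) we have $y_{ab}=-y_{ba}$ and $\sum_{b\sim a}y_{ab}=0$. So for
fixed $x$ the numbers $y_{ab}(x)$ form a circulation on $\Lambda$. A circulation
is a positive combination of simple directed cycles in which no edge is used in
both directions, and $t(\cdot,x)$ is additive over such a decomposition. It
therefore suffices to show that a simple cycle $a,v_1,v_2,\dots$ through $a$ has
at least $m-2$ vertices outside $\st(a)$. Let $j\ge2$ be the least index with
$v_j\sim a$. Then $a,v_1,\dots,v_j$ is a cycle, so $j\ge m$. The vertices
$v_2,\dots,v_{j-1}$ lie outside $\st(a)$, and (\ref{link}) follows.

Choose $a_0$ and $x_0$ with $t(a_0,x_0)>0$, and put $\tau(x)=\max_at(a,x)$. Note
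that $\tau\in V$. Let $U_k$ be the set of products
$u=a_k^{e_k}\cdots a_1^{e_1}$ with $e_i\ne0$ and $a_i\notin\st(a_{i-1})$ for
$1\le i\le k$. Applying (\ref{link}) and (\ref{line}) alternately, $k$ times
each, we get
$$(m-2)^k\,t(a_0,x_0)\le\sum_{u\in U_k}\tau(ux_0).$$
The products in $U_k$ are reduced and admit no interchange. So they represent
distinct group elements, and $|u|=\sum|e_i|$. By H\"older's inequality the right
hand side is at most
$$\Big(\sum_{u\in A(\Lambda)}\tau(ux_0)^pe^{\delta|u|}\Big)^{1/p}
\Big(\sum_{u\in U_k}e^{-\delta|u|/(p-1)}\Big)^{(p-1)/p}.$$
The first factor is finite and does not depend on $k$. Since
$\sum_{j\ne0}e^{-s|j|}\le2/s$ for $s>0$, the sum in the second factor is at most
$(2|\Lambda|(p-1)/\delta)^k$. Taking $k$th roots and letting $k$ tend to
infinity gives the stated inequality.
\qed

\medskip
For $m\ge4$ let $\lambda_m$ be the largest root of
$\lambda^2-(m-2)\lambda+1=0$. As $\lambda_m+\lambda_m^{-1}=m-2$, we have
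$$1\le\lambda_m<m-2.$$
The cycles constructed next imitate the alternating sums that give top-degree
cycles on buildings, see \cite{dy,ln}.

\begin{lemma}\label{upper}
Let $m\ge4$, $p>1$ and $\delta\ge0$. If $\lambda_me^{\delta N}<N^{p-1}$ for some
positive integer $N$, then $H_2(A(C_m);\ell^p_\delta(A(C_m)))\ne0$.
\end{lemma}

\proof Let $W$ be the right-angled Coxeter group of $C_m$, with generators
$s_a$. We use the following standard facts \cite{da}. An expression
$s_{a_1}\cdots s_{a_k}$ has minimal length if and only if $a_1\cdots a_k$ is
reduced in the sense above. Two minimal expressions of the same element differ
by commutations. Finally,
$$\sum_{w\in W}t^{|w|}=\frac{(1+t)^2}{1-(m-2)t+t^2},$$
so this series converges for $0\le t<1/\lambda_m$.

For a vertex $a$ define elements $\mu_a$ and $\phi_a$ of the group ring of
$\langle a\rangle$ by
$$\mu_a=\frac{a+a^2+\dots+a^N}N,\qquad (a-1)\phi_a=1-\mu_a.$$
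For $w\in W$ with minimal expression $s_{a_1}\cdots s_{a_k}$ put
$\mu_w=\mu_{a_1}\cdots\mu_{a_k}$. This does not depend on the expression. We
regard $\mu_w$ as a function on $A(C_m)$. By the normal form theorem it equals
$N^{-|w|}$ on a set of $N^{|w|}$ elements, each of length at most $N|w|$, and it
vanishes elsewhere. Moreover, these sets are disjoint for distinct $w$.

For a set $J$ of vertices let $W^J$ consist of those $w$ with $|s_aw|>|w|$ for
all $a\in J$, and put
$$\xi_J=\sum_{w\in W^J}(-1)^{|w|}\mu_w.$$
This function belongs to $\ell^p_\delta(A(C_m))$, because
$$\sum_x|\xi_J(x)|^pe^{\delta|x|}\le
\sum_{w\in W}\left(N^{1-p}e^{\delta N}\right)^{|w|}<\infty .$$
Every $w\in W$ factors uniquely as $w'w''$, with $w'$ in the subgroup generated
by $\{s_a\mid a\in J\}$ and $w''\in W^J$, and then $|w|=|w'|+|w''|$. It follows
that for $a\sim b$ we have
$$\xi_\emptyset=(1-\mu_a)\xi_{\{a\}},\qquad
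\xi_{\{a\}}=(1-\mu_b)\xi_{\{a,b\}}.$$

Orient the cycle $C_m$. When $b$ is the successor of $a$, put
$z_{ab}=\phi_a\phi_b\,\xi_{\{a,b\}}$ and $z_{ba}=-z_{ab}$. If $c$ is the
predecessor of $a$, then
$$(b-1)z_{ab}+(c-1)z_{ac}
=\phi_a(1-\mu_b)\xi_{\{a,b\}}-\phi_a(1-\mu_c)\xi_{\{a,c\}}=0,$$
as both terms equal $\phi_a\xi_{\{a\}}$. So $z$ satisfies (\ref{cycle}). It is
non-zero, because $(a-1)(b-1)z_{ab}=\xi_\emptyset$ takes the value $1$ at the
identity.
\qed

\medskip
A regular map may divide the rate of decay by its Lipschitz constant. In Lemma
\ref{lower} this loss is raised to the power $p-1$, so it disappears as $p$
tends to $1$.

\begin{theorem}\label{girth}
Let $\Gamma$ and $\Lambda$ be finite graphs. If there is a regular map
$A(\Gamma)\to A(\Lambda)$, then $\girth(\Lambda)\le\girth(\Gamma)$. In
particular, $A(C_m)$ does not coarsely embed in $A(C_n)$ when $m<n$.
\end{theorem}

\proof Suppose that $m=\girth(\Gamma)<\girth(\Lambda)$. Then $\Lambda$ has no
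triangle, so $H=A(\Lambda)$ satisfies $\cd H\le2$. A shortest cycle of $\Gamma$
is an induced subgraph, so $G=A(C_m)$ is a subgroup of $A(\Gamma)$. By
restriction we obtain a regular map $G\to H$. Let $L$ be its Lipschitz constant.

If $m=3$, then $G=\Z^3$. Let $V$ be the solid module of all functions on $G$.
Then $H_3(G;V)\cong V^G\ne0$, whereas $H_3(H;\F_G)=0$. This is impossible by
Lemma \ref{induce}.

Now let $m\ge4$. Choose numbers $\eta>0$ and $\beta$ with
$$\lambda_me^\eta<\beta<m-2.$$
For an integer $N\ge2$ put $p=1+\log\beta/\log N$ and $\delta=\eta/N$. Then
$N^{p-1}=\beta$, and Lemma \ref{upper} gives $H_2(G;\ell^p_\delta(G))\ne0$. By
Theorem \ref{top} we have $H_2(H;\ell^p_{\delta/L}(H))\ne0$. Lemma \ref{lower}
therefore yields
$$(m-2)^p\le\left(\frac{2|\Lambda|L(p-1)N}\eta\right)^{p-1}
=\beta\left(\frac{2|\Lambda|L(p-1)}\eta\right)^{p-1}.$$
As $N$ tends to infinity, $p$ tends to $1$, and so does the last factor. In the
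limit we get $m-2\le\beta$, contrary to the choice of $\beta$.
\qed

\end{document}
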